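# Calabi–Yau factors of Fourier–Mukai partners

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the derived category of a simply connected smooth complex projective variety detects its direct factors with trivial canonical bundle. If two such varieties are derived equivalent and one splits as $F\times M$ with $\omega_F$ trivial, then the other splits as $F'\times M'$. The factors $F$ and $F'$ have the same Beauville–Bogomolov type and isomorphic Hochschild cohomology algebras. There is no restriction on $M$, on the dimension, or on the kernel of the equivalence.

As an application, we consider simply connected varieties with nef anticanonical bundle. In this class, rational connectedness, the dimension of the rational quotient and the algebra $H^*(X,\mathcal O_X)$ are derived invariants.

## 1. Introduction

Let $Y$ be a simply connected smooth complex projective variety. If $-K_Y$ is nef, then the theorems of Beauville–Bogomolov [Be] and Cao–Höring [CH] give a decomposition
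$$Y\cong F_1\times\cdots\times F_r\times M. \tag{1.1}$$
Here $M$ is rationally connected, and each $F_i$ is an irreducible holomorphic symplectic manifold or a strict Calabi–Yau manifold of dimension at least three. We call the list of the dimensions and kinds of the $F_i$ the *type* of $F_1\times\cdots\times F_r$.

This paper asks whether the category $D^b(Y)$ sees the factors $F_i$. We prove that it does, and that the positivity of $-K_Y$ plays no role: a direct factor with trivial canonical bundle reappears in every simply connected Fourier–Mukai partner.

### 1.1. Main results

Our first result makes no assumption on fundamental groups.

**Theorem 1.1** (Theorem 4.3). *Let $F$ and $M$ be smooth projective varieties such that $\omega_F\cong\mathcal O_F$, $H^1(F,\mathcal O_F)=0$ and $p=\dim F>0$. Let $X$ be a smooth projective variety with $D^b(X)\simeq D^b(F\times M)$. Then $X$ has a nowhere vanishing holomorphic $p$-form, and there is a finite étale cover*
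$$F'\times M'\to X$$
*with $\dim F'=p$ and $\omega_{F'}\cong\mathcal O_{F'}$.*

In the simply connected case, we can also compare the two factors.

**Theorem 1.2** (Theorem 4.4). *Suppose in addition that $X$ and $F$ are simply connected. Then $X\cong F'\times M'$, where $F'$ has the same type as $F$. Moreover, there are an isomorphism of graded algebras $HH^*(F)\cong HH^*(F')$ and an isomorphism $H^*(F,\mathbb Q)\cong H^*(F',\mathbb Q)$ which preserves $\bigoplus_{r-q=k}H^{r,q}$ for every $k$.*

Combining this with (1.1) gives the following.

**Corollary 1.3** (Corollary 4.5). *Let $X$ and $Y$ be derived equivalent simply connected smooth projective varieties, and assume that $-K_Y$ is nef. Then:*

1. *$X$ has a decomposition (1.1) of the same type as that of $Y$.*
2. *The graded algebras $H^*(X,\mathcal O_X)$ and $H^*(Y,\mathcal O_Y)$ are isomorphic.*
3. *The rational quotients of $X$ and $Y$ have the same dimension. In particular, $X$ is rationally connected if and only if $Y$ is.*

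### 1.2. Outline of the proof

The support of the kernel determines fibrations of dense open subsets of $X$ and $F\times M$ over a common base. Their fibers have torsion canonical bundle, and corresponding fibers are derived equivalent. On the canonical cover $V$ of a fiber in $X$, the Hochschild cohomology is therefore a tensor product with one factor $HH^*(F)$.

The main step shows that the Lefschetz operators of $V$ respect this tensor product, although it has no geometric meaning on $V$ at the outset. The lowest weight vector in $HH^*(F)$ is then a decomposable $p$-vector field on $V$. Since it comes from a global Hochschild class, it extends to $X$. There it defines a regular foliation with trivial canonical bundle, whose leaves give $F'$.

### 1.3. Relation to earlier work

**1.3.1. Ricci-flat manifolds.** The closest result is due to Huybrechts–Nieper-Wißkirchen [HN]. They proved that a partner of an abelian variety is abelian, and that a partner of an irreducible symplectic manifold is irreducible symplectic. Abuaf [Ab2] gave a new proof of the second statement. Taelman [Ta] used the action of $HH^*$ on cohomology to prove the derived invariance of the Looijenga–Lunts–Verbitsky algebra, and we use the same action. To our knowledge, it was not known in general that a strict Calabi–Yau manifold cannot be derived equivalent to a product of two such manifolds.

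**1.3.2. Holomorphic forms.** A conjecture attributed to Kontsevich predicts that Hodge numbers are derived invariants. This is known for $h^{0,1}$ by Popa–Schnell [PS] and for $h^{0,2}$ by Abuaf [Ab3]. It is known for all $h^{0,q}$ in dimension at most four [Ab1] and for varieties of maximal Albanese dimension [CP]. Corollary 1.3 (2) adds a class of varieties of arbitrary dimension with trivial Albanese map.

The idea of reducing an equivalence to fibers with trivial canonical class goes back to Kawamata [Ka] and Toda [To]; see also Lieblich–Olsson [LO].

**1.3.3. What remains open.** We do not prove the derived invariance of $h^{0,q}$ or of rational connectedness for all varieties. Our argument needs an actual product on one side, and it does not apply to a free quotient $(F\times M)/G$. Simple connectedness of $X$ is a real hypothesis in Theorem 1.2, since it is not a derived invariant [Sc]. We also do not know whether $F$ and $F'$ are derived equivalent.

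### 1.4. Notations and conventions

Varieties are irreducible and defined over $\mathbb C$, and equivalences are exact and $\mathbb C$-linear. A variety is *$K$-trivial* if it is smooth and projective with trivial canonical bundle. The *rational quotient* is the base of the maximal rationally connected fibration. Tensor products, commutators and derivations follow the Koszul sign rule.

## 2. Hochschild structures of $K$-trivial varieties

In this section, we show that a tensor decomposition of the Hochschild structure of a $K$-trivial variety comes from a splitting of its tangent bundle. One algebraic lemma is deferred to Section 5.

### 2.1. Cohomological equivalences

Let $V$ be $K$-trivial of dimension $d$, with holomorphic volume form $\Omega$. Consider the graded commutative algebra
$$HT^k(V)=\bigoplus_{q+s=k}H^q(V,\wedge^sT_V).$$
By Serre duality, $HT^{2d}(V)$ is a line, and the product $HT^k\times HT^{2d-k}\to HT^{2d}$ is a perfect pairing. Contraction makes $H^*(V,\mathbb C)$ a free $HT^*(V)$-module with generator $\Omega$, and
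$$HT^k(V)\,\Omega=\bigoplus_{q-r=k-d}H^{r,q}(V).$$
Complex conjugation thus exchanges $HT^k\Omega$ and $HT^{2d-k}\Omega$.

For an operator $u$ on $H^*(V,\mathbb C)$, put $\bar u(\alpha)=\overline{u(\bar\alpha)}$. An element $a\in H^k(\mathcal O_V)$ acts by cup product, so $\bar a$ is the cup product with a holomorphic $k$-form.

**Definition 2.1.** A *cohomological equivalence* between $K$-trivial varieties $V$ and $W$ is a pair of isomorphisms
$$HT^*(V)\cong HT^*(W),\qquad H^*(V,\mathbb Q)\cong H^*(W,\mathbb Q).$$
The first is required to be an isomorphism of graded algebras. The second, after complexification, must be compatible with the module structures and must identify the lines of holomorphic volume forms.

**Theorem 2.2** ([CV, CRV, MS]; see also [Ta]). *A derived equivalence of $K$-trivial varieties induces a cohomological equivalence. On $H^*(-,\mathbb Q)$ it is given by the Mukai vector of the kernel. On $HT^*$ it is the induced isomorphism of $HH^*$, transported by the Todd-twisted Hochschild–Kostant–Rosenberg (HKR) isomorphism.*

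### 2.2. The Lefschetz action

Fix an ample class $\omega$ on $V$, and give $V$ the Ricci-flat metric in this class. Holomorphic forms and polyvector fields on $V$ are then parallel [Be].

The Lefschetz operators $L,\Lambda$ generate an action of $\mathfrak{sl}_2$ on $H^*(V,\mathbb Q)$, which kills $\Omega$ and preserves each $HT^k\Omega$. We transfer it to $HT^*(V)$ through $a\mapsto a\Omega$. The next lemma is a familiar part of Calabi–Yau Hodge theory; compare [CZ].

**Lemma 2.3.** *The Lie algebra $\mathfrak{sl}_2$ acts on $HT^*(V)$ by derivations of degree zero.*

*Proof.* At a point of $V$, differential forms are a free module on $\Omega$ over the exterior algebra of $\overline T^*\oplus T$. The pointwise operators $L$ and $\Lambda$ kill $\Omega$, and their commutators preserve the space of operators $\overline T^*\oplus T$. So they act on this exterior algebra by derivations.

The product in $HT^*(V)$ is the harmonic part of the pointwise product of harmonic representatives. The lemma follows because $L$ and $\Lambda$ commute with harmonic projection. $\square$

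The weight of $H^q(\wedge^sT_V)$ is $q-s$. Hence every weight $w$ of $HT^k(V)$ satisfies
$$w\equiv k \pmod 2,\qquad |w|\leq\min(k,\,2d-k). \tag{2.1}$$
The subspaces of $HT^k(V)$ of weights $k$ and $-k$ are $H^k(\mathcal O_V)$ and $H^0(\wedge^kT_V)$. The weights $\pm d$ occur in $HT^*(V)$ with multiplicity one.

### 2.3. Tensor decompositions

Until Proposition 2.7, we fix a cohomological equivalence between $V$ and $F\times N$. Here $F$ and $N$ are $K$-trivial, $p=\dim F>0$ and $H^1(\mathcal O_F)=0$. It gives identifications
$$A:=HT^*(V)=A_1\otimes A_2,\qquad H:=H^*(V,\mathbb C)=H_1\otimes H_2,$$
where the index $1$ refers to $F$ and the index $2$ to $N$. The second identification is defined over $\mathbb Q$, and we scale the volume forms so that $\Omega=\Omega_1\otimes\Omega_2$. By Serre duality and Hodge symmetry, $H^0(T_F)=0$. Thus $A_1^1=0$.

**Proposition 2.4.** *The subalgebras $A_1$ and $A_2$ are stable under the Lefschetz action of $V$. The action on $H$ is the tensor product of the resulting actions on $H_1$ and $H_2$, and these are defined over $\mathbb Q$.*

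*Proof.* Let $x\in\mathfrak{sl}_2(\mathbb Q)$. Write $x=\sum_jx_j$, where $x_j$ raises the $A_1$-degree by $j$ and lowers the $A_2$-degree by $j$. Each $x_j$ is a derivation by Lemma 2.3. Since $x$ is real and conjugation reverses both gradings of $H$, we have $\overline{x_j}=x_{-j}$.

Let $j>0$. The derivation $x_j$ vanishes on $A_1$ for degree reasons, so it is $A_1$-linear. Therefore
$$x_j=\sum_i a_i\otimes u_i,\qquad a_i\in A_1^j,$$
with linearly independent operators $u_i$ on $H_2$. Similarly $x_{-j}$ vanishes on $A_2$. It is therefore a sum of terms $\delta\otimes c$, with $c\in A_2^j$ and $\delta$ a derivation of $A_1$ of degree $-j$. Comparing this with $x_{-j}=\sum_i\bar a_i\otimes\bar u_i$, we see that each $\bar a_i$ is a derivation of $A_1\cong H_1$.

Suppose that $a_i\neq0$. Multiplication by $a_i$ is a nonzero map $A_1^{2p-j}\to A_1^{2p}$. Conjugating, we find that the derivation $\bar a_i$ is nonzero on $A_1^j$. Lemma 5.1, applied to $F$, gives $j=1$. This contradicts $A_1^1=0$.

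Hence $x=x_0$, which preserves $A_1$ and $A_2$. So $x=x'\otimes1+1\otimes x''$ on $H$, where $x\mapsto x'$ and $x\mapsto x''$ are representations of $\mathfrak{sl}_2$. The operators $x'$ and $x''$ are traceless, so they are normalized partial traces of $x$. In particular, they are rational. $\square$

**Lemma 2.5.** *The extreme weights of $A_1$ are $\pm p$, and those of $A_2$ are $\pm(d-p)$. Each has multiplicity one. The corresponding lines are spanned by elements*
$$e_1\in H^p(\mathcal O_V),\quad \pi_1\in H^0(\wedge^pT_V),\qquad e_2\in H^{d-p}(\mathcal O_V),\quad \pi_2\in H^0(\wedge^{d-p}T_V).$$

*Proof.* The top degree part of $A_2$ is a line, hence a trivial representation. So $A_1^k$ embeds equivariantly in both $A^k$ and $A^{k+2d-2p}$. By (2.1), its weights are at most $\min(k,2p-k)$ in absolute value.

Thus the weights of $A_1$ lie in $[-p,p]$, and the endpoints can occur only in degree $p$. The same holds for $A_2$ with $d-p$ in place of $p$. The weights $\pm d$ occur exactly once in $A_1\otimes A_2$, which proves the lemma. $\square$

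### 2.4. The parallel subbundle

**Proposition 2.6.** *There is a parallel subbundle $\mathcal G\subset T_V$ of rank $p$ such that $\pi_1$ spans $\wedge^p\mathcal G$. It is the kernel of the holomorphic form $\sigma_2=\bar e_2$, and its leaves are compact.*

*Proof.* This is clear if $p=d$, so assume $p<d$. Let $\mathcal G$ be the image of the contraction $\pi_1\colon\Omega_V^{p-1}\to T_V$. It is a parallel subbundle, and $\pi_1$ is a section of $\wedge^p\mathcal G$. So $\operatorname{rank}\mathcal G\geq p$.

Put $a=L^{p-1}\pi_1\in A_1\cap H^{p-1}(T_V)$. Up to a nonzero constant, $a$ is represented by the parallel tensor obtained from $\pi_1$ by lowering $p-1$ indices with the metric.

The operator $e_2$ acts only on the factor $H_2$, and so does its conjugate. Hence the cup product with $\sigma_2$ commutes with $a$. Since $a$ kills $1\in H^0(V)$, we obtain
$$a\,\sigma_2=\pm\,\sigma_2\cup(a\cdot 1)=0\quad\text{in }H.$$
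The left side is represented by a parallel form, which must therefore vanish pointwise. This says exactly that $\mathcal G\subset\ker\sigma_2$. The kernel of a nonzero $(d-p)$-form has rank at most $p$. Thus $\mathcal G=\ker\sigma_2$ has rank $p$, and both $\pi_1$ and $\sigma_2$ are decomposable.

It remains to show that the leaves are compact. The class $1$ has weight $-d$, so it is a product of lowest weight vectors of $H_1$ and $H_2$. Applying $\bar e_2e_2$ shows that the nonzero class $\sigma_2\wedge\bar\sigma_2$ is the product of a lowest weight vector of $H_1$ and a highest weight vector of $H_2$. By Proposition 2.4 and Lemma 2.5, it is a multiple of a rational class.

Now pass to a Beauville–Bogomolov cover $T\times\prod_iV_i$ of $V$, where $T$ is an abelian variety and the $V_i$ have irreducible holonomy. The parallel bundle $\mathcal G$ is the sum of a constant subbundle $\mathcal G_T\subset T_T$ and some of the $T_{V_i}$. So $\sigma_2$ is the product of a decomposable form $\sigma_T$ with kernel $\mathcal G_T$ and the volume forms of the remaining $V_i$.

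It follows that $\sigma_T\wedge\bar\sigma_T$ is a multiple of a rational class. Its kernel is then a rational subspace of $H_1(T,\mathbb R)$. Hence $\mathcal G_T$ is tangent to an abelian subvariety, and all leaves are compact. $\square$

**Proposition 2.7.** *Suppose that $V=F'\times N'$, with $\mathcal G=T_{F'}$ and $H^1(\mathcal O_{F'})=0$. Then $F$ is cohomologically equivalent to $F'$, and $N$ to $N'$.*

*Proof.* The perfect pairing on $A_i$ is $\mathfrak{sl}_2$-invariant, so $s_i=e_i\pi_i$ spans the top degree part of $A_i$. The operator $\bar s_i$ on $H_i$ has rank one and image $\mathbb C\Omega_i$. Therefore
$$A_1\Omega=\operatorname{Im}(\bar s_2),\qquad A_2\Omega=\operatorname{Im}(\bar s_1). \tag{2.2}$$
By Proposition 2.6, the bundle $\mathcal G$ determines the lines of $\pi_1$ and $e_2$. Through the Lefschetz action, it also determines those of $e_1$ and $\pi_2$. So $\mathcal G$ determines $A_1$ and $A_2$ by (2.2). The Künneth decomposition for $V=F'\times N'$ gives the same bundle $\mathcal G$. Hence
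$$A_1=HT^*(F'),\qquad A_2=HT^*(N').$$

The operators $a\,\bar s_i\,c$ with $a,c\in A_i$ span $\operatorname{End}(H_i)$. Thus the subalgebra of $\operatorname{End}(H)$ generated by $A_1$ and $\overline{A_1}$ equals both $\operatorname{End}H^*(F,\mathbb C)$ and $\operatorname{End}H^*(F',\mathbb C)$. Taking rational points and applying the Skolem–Noether theorem, we get an isomorphism $H^*(F,\mathbb Q)\cong H^*(F',\mathbb Q)$ compatible with $A_1$ and $\overline{A_1}$. It preserves the image of $\bar s_1$, which is the line of volume forms. The argument for $N$ is the same. $\square$

**Corollary 2.8.** *Cohomologically equivalent simply connected $K$-trivial varieties have the same type.*

*Proof.* Let $F$ and $F'$ be two such varieties. They have the same dimension $p$, and we use induction on $p$. Suppose that $F=F_1\times F_2$ nontrivially. Proposition 2.6 gives a parallel subbundle of $T_{F'}$, which is tangent to a direct factor because $F'$ is simply connected. We conclude by Proposition 2.7 and the induction hypothesis.

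By symmetry, we may now assume that both varieties are irreducible. We claim that $F$ is symplectic if and only if $\bar a(a\Omega)=0$ for some nonzero $a\in HT^2(F)$. This condition is preserved by cohomological equivalences.

If $F$ is symplectic, a generator of $H^2(\mathcal O_F)$ satisfies the condition. If $F$ is strict Calabi–Yau, then $HT^2(F)=H^1(T_F)$, and $a\Omega\in H^{p-1,1}(F)$ is primitive. Since $\bar a$ is a derivation of the cup product, the Hodge–Riemann relations give
$$\int_F\bar a(a\Omega)\wedge\bar\Omega=\pm\int_Fa\Omega\wedge\overline{a\Omega}\neq0$$
for every $a\neq0$. $\square$

## 3. Reduction to fibers with trivial canonical bundle

In this section, we let $Y=F\times M$ with $F$ a $K$-trivial variety, and we fix an equivalence $\Phi\colon D^b(X)\to D^b(Y)$. We restrict $\Phi$ to the fibers of two rational fibrations.

Let $S\subset X\times Y$ be the support of the kernel. The fibers of both projections of $S$ are nonempty and connected. Moreover, $K_X$ and $K_Y$ have the same degree on every complete curve in $S$; see [Ka] and [Hu, Section 6.1].

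### 3.1. The fibrations

We use the following form of the quotient theorem of Campana and Kollár.

**Theorem 3.1** ([Ko, Theorem IV.4.16], [Cam]). *Let $U\to Q$ be a morphism of projective schemes with connected fibers. Let $U\to Z$ be a surjection onto a smooth projective variety. Consider the equivalence relation on $Z$ generated by the images of the fibers of $U\to Q$. Then there is a proper morphism, defined on a dense open subset of $Z$, whose fibers are equivalence classes.*

**Proposition 3.2.** *There are dense open subsets $X^\circ\subset X$ and $M^\circ\subset M$, a smooth affine variety $B$, and smooth projective morphisms $X^\circ\to B\leftarrow M^\circ$ with the following properties.*

1. *The fibers $X_b$ and $M_b$ are connected and have torsion canonical bundles.*
2. *For $Y^\circ=F\times M^\circ$, we have*
$$S\cap(X^\circ\times Y)=S\cap(X\times Y^\circ)\subset X^\circ\times_BY^\circ.$$

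*Proof.* Let $U$ be the image of $S$ in $X\times M$. Both projections of $U$ have nonempty connected fibers. Since $K_Y$ is the pull-back of $K_M$, the classes $K_X$ and $K_M$ have the same degree on every curve in $U$.

Consider the equivalence relation on $X\sqcup M$ generated by $U$. Its restriction to $X$ is generated by the fibers of $U\to M$, and its restriction to $M$ by the fibers of $U\to X$. Theorem 3.1 gives proper morphisms $X^\circ\to B_X$ and $M^\circ\to B_M$ whose fibers are classes.

The correspondence $U$ matches the classes in $X$ bijectively with those in $M$. It takes proper closed unions of classes to proper closed unions of classes. So after shrinking, we may assume that $X^\circ$ and $M^\circ$ correspond to each other. The image of $U\cap(X^\circ\times M^\circ)$ in $B_X\times B_M$ is then the closed graph of a bijection. Shrinking again, we may assume that it is the graph of an isomorphism of smooth affine varieties, and that both morphisms are smooth. This gives (2).

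For (1), let $Z$ be a closed subset of $X$ or $M$ on whose curves the canonical class has degree zero. The image of $Z$ under $U$ has the same property, since every curve in this image lifts to a curve in $U$ lying over $Z$. Starting from a point and iterating, we exhaust its class by countably many closed subsets with this property. An irreducible fiber equals one of them. So $K_{X_b}$ and $K_{M_b}$ are numerically trivial, and hence torsion. $\square$

### 3.2. Equivalences of fibers

For $b\in B$, let $V_b\to X_b$ and $N_b\to M_b$ be the canonical covers. They are finite étale covers, and $V_b$ and $N_b$ are $K$-trivial. Write
$$j_b\colon V_b\to X,\qquad k_b\colon F\times N_b\to Y$$
for the natural maps.

**Proposition 3.3.** *For every $b\in B$, there is an equivalence $\Psi_b\colon D^b(V_b)\to D^b(F\times N_b)$ such that $\Phi\circ j_{b*}\cong k_{b*}\circ\Psi_b$.*

*Proof.* The kernels of $\Phi$ and $\Phi^{-1}$ are both supported on $S$. By Proposition 3.2 (2), they restrict to inverse equivalences of the dg-categories $\operatorname{Perf}(X^\circ)$ and $\operatorname{Perf}(Y^\circ)$.

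Both categories have $HH^0$ equal to $R=\Gamma(B,\mathcal O_B)$. The induced automorphism of $R$ is the identity, because objects supported over a point of $B$ go to objects supported over the same point.

An $R$-linear structure on a dg-category is a morphism of $E_2$-algebras from $R$ to its Hochschild cochains [Lu, Section 5.3.1]. Here the Hochschild cohomology vanishes in negative degrees. Such a morphism factors through the connective cover, so it is determined by the ring homomorphism $R\to HH^0$. Thus the restricted equivalence is $R$-linear.

Base change to $b$ gives an equivalence $D^b(X_b)\simeq D^b(F\times M_b)$; see [BFN]. It commutes with restriction to the fibers, and hence with push-forward by adjunction.

Finally, by Bridgeland–Maciocia [BM], an equivalence of varieties with torsion canonical bundle lifts to their canonical covers, compatibly with push-forward. The canonical cover of $F\times M_b$ is $F\times N_b$. $\square$

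## 4. Proofs of the main theorems

In this section, we extend the subbundle of Proposition 2.6 from the fibers to $X$. We keep the notation of Section 3, and assume that $H^1(\mathcal O_F)=0$ and $p=\dim F>0$. Fix an ample class $\omega$ on $X$, and polarize $V_b$ by $j_b^*\omega$. By Theorem 2.2 and Proposition 3.3, the results of Subsections 2.3 and 2.4 apply to each $V_b$.

### 4.1. The global foliation

For a smooth variety $Z$ and $a\in HH^p(Z)$, let $\operatorname{sym}(a)\in H^0(\wedge^pT_Z)$ be the image of $a$ under the edge map of the local-to-global spectral sequence. This is the $H^0(\wedge^pT_Z)$-component of $a$ under the HKR isomorphism, and the Todd twist does not change it.

The class $a$ defines a natural transformation $\mathrm{id}\to[p]$ of $D^b(Z)$. Up to a universal non-zero constant, its value on a skyscraper sheaf is
$$\operatorname{sym}(a)(z)\in\wedge^pT_zZ=\operatorname{Ext}^p(\mathcal O_z,\mathcal O_z). \tag{4.1}$$

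**Proposition 4.1.** *There are a subbundle $\mathcal G\subset T_X$ of rank $p$, a generator $\pi$ of $\wedge^p\mathcal G$ and a form $\sigma\in H^0(\Omega_X^p)$ with $\sigma(\pi)=1$. For every $b\in B$, the bundle $j_b^*\mathcal G$ is the subbundle of $T_{V_b}$ given by Proposition 2.6.*

*Proof.* For $a\in HH^p(F)$, let $a_X\in HH^p(X)$ and $a_b\in HH^p(V_b)$ correspond to $a\boxtimes1$ under $\Phi$ and $\Psi_b$. The functor $k_{b*}$ intertwines the two transformations $a\boxtimes1$. Hence $j_{b*}$ intertwines $a_b$ and $a_X$. Evaluating on skyscraper sheaves and using (4.1), we find
$$j_b^*\operatorname{sym}(a_X)=\wedge^p(dj_b)\big(\operatorname{sym}(a_b)\big). \tag{4.2}$$

The element $\operatorname{sym}(a_b)$ is the weight $-p$ component of $a_b\in A_1^p$. By Proposition 2.4 and Lemma 2.5, it is a multiple of the polyvector $\pi_1$ on $V_b$. Fix $b_0\in B$, choose $a$ with $\operatorname{sym}(a_{b_0})=\pi_1$, and set $\pi=\operatorname{sym}(a_X)$.

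Contract $\pi$ with $\omega^p\in H^p(\Omega_X^p)$ to get a class $e\in H^p(X,\mathcal O_X)$, and let $\sigma=\bar e$. By (4.2), $j_{b_0}^*e$ is the contraction of $\pi_1$ with $j_{b_0}^*\omega^p$. Computing this with the Ricci-flat metric on $V_{b_0}$, we see that $j_{b_0}^*\sigma$ is a nonzero multiple of the metric dual of $\pi_1$.

So the holomorphic function $\sigma(\pi)$ is nonzero on $X_{b_0}$. It is constant because $X$ is projective, and we rescale $\sigma$ to make it $1$. In particular, $\pi$ vanishes nowhere.

By (4.2) and Proposition 2.6, the polyvector $\pi$ is decomposable on $X^\circ$. This is a closed condition, so it holds on $X$. Thus $\pi$ defines the required subbundle. $\square$

### 4.2. The splitting

We recall the structure theorem for foliations that we need.

**Theorem 4.2** ([LPT, Theorem 5.6]; see also [Dr]). *Let $X$ be a smooth projective variety, and let $\mathcal G\subset T_X$ be an involutive subbundle with trivial determinant whose general leaf is compact. Then there is a finite étale cover $F'\times M'\to X$ on which $\mathcal G$ pulls back to $T_{F'}$.*

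**Theorem 4.3.** *The variety $X$ has a nowhere vanishing holomorphic $p$-form and a finite étale cover $F'\times M'\to X$, where $F'$ is $K$-trivial of dimension $p$.*

*Proof.* Take $\mathcal G$, $\pi$ and $\sigma$ as in Proposition 4.1. The form $\sigma$ vanishes nowhere, and $\pi$ trivializes $\det\mathcal G$.

Over $X^\circ$, the bundle $\mathcal G$ is tangent to the fibers, and it pulls back to a parallel subbundle with compact leaves on each $V_b$. So it is involutive on $X^\circ$, and therefore on $X$, and its general leaf is compact. Now apply Theorem 4.2. $\square$

**Theorem 4.4.** *If $X$ and $F$ are simply connected, then $X\cong F'\times M'$, where $F'$ is cohomologically equivalent to $F$ and has the same type.*

*Proof.* The cover in Theorem 4.3 is an isomorphism, so $F'$ is simply connected and $\mathcal G=T_{F'}$. Each $X_b$ is a union of leaves, hence of the form $F'\times M_b'$. Its canonical cover is then $V_b=F'\times N'$, and the subbundle of Proposition 2.6 is $T_{F'}$. The theorem follows from Proposition 2.7 and Corollary 2.8. $\square$

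### 4.3. Varieties with nef anticanonical bundle

**Corollary 4.5.** *The three statements of Corollary 1.3 hold.*

*Proof.* Every curve in $X$ lifts to the support of the kernel, so $-K_X$ is nef. Thus [CH] applies to both varieties. Denote the dimension of the rational quotient by $\rho(-)$. It is additive in products.

Write $Y=F\times M$ as in (1.1), where $F$ is the product of the $F_i$. By Theorem 4.4, we have $X\cong F'\times M'$ with $F'$ of the same type as $F$; this is trivial if $F$ is a point. Therefore
$$\rho(X)=\dim F'+\rho(M')\geq\dim F=\rho(Y).$$
Exchanging $X$ and $Y$ gives equality. So $M'$ is rationally connected, which proves (1) and (3).

Rationally connected varieties have no higher cohomology of the structure sheaf. Hence $H^*(X,\mathcal O_X)=H^*(F',\mathcal O_{F'})$ and $H^*(Y,\mathcal O_Y)=H^*(F,\mathcal O_F)$. These algebras depend only on the type, which proves (2). $\square$

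## 5. Derivations of negative degree

In this section, we prove the lemma used in Proposition 2.4. The argument combines an odd analogue of Zariski's lemma on derivations with the bounds (2.1).

**Lemma 5.1.** *Let $F$ be $K$-trivial of dimension $p$, and put $A=HT^*(F)$. Suppose that $j>0$ and that some derivation of $A$ of degree $-j$ is nonzero on $A^j$. Then $j=1$.*

*Proof.* We use the Lefschetz action of $F$ itself. For $j>0$, let $K^j\subset A^j$ be the common kernel of all derivations of degree $-j$. It is stable under $\mathfrak{sl}_2$, because the commutator of such a derivation with an element of $\mathfrak{sl}_2$ is again one. Choose stable complements $U^j$, and put $U=\bigoplus_{j>0} U^j$. We must show that $U=U^1$.

If $j$ is even, then $U^j=0$. Indeed, if $\delta(a)=1$ and $a^m=0\neq a^{m-1}$, then $0=\delta(a^m)=ma^{m-1}$, which is absurd.

Choose a homogeneous basis $u_1,\dots,u_r$ of $U$, and let $s=\sum_i\deg u_i$. The $u_i$ are odd, and their product is $\mathfrak{sl}_2$-invariant. Multiplication by this product therefore defines an equivariant map of degree $s$:
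$$A/(U)\longrightarrow A,\qquad a\longmapsto u_1\cdots u_r\,a. \tag{5.1}$$

We claim that (5.1) is injective. Choose homogeneous derivations $\delta_i$ such that the matrix $(\delta_i(u_k))$ is the identity modulo elements of positive degree. Its entries have even degree, and its determinant is a unit. The claim follows from the congruence
$$\delta_r\cdots\delta_1(u_1\cdots u_r\,a)\equiv\pm\det\big(\delta_i(u_k)\big)\,a \pmod{(U)}.$$

By (2.1) and the claim, a weight of $A/(U)$ in degree $k$ is at most $k$, and also at most $2p-k-s$. So all weights of $A/(U)$ are at most $p-s/2$.

The largest weight of $\wedge^*U$ is the sum of the positive weights of $U$. The weights of $U^j$ are odd and at most $j$, and exactly half of them are positive. If $U^j\neq0$, then the weight $1$ occurs among them. Hence this sum is at most $s/2$, and it is strictly smaller if $U^j\neq0$ for some $j>1$.

Finally, filter $A$ by the powers of the ideal $(U)$. The associated graded representation is a quotient of $\wedge^*U\otimes A/(U)$. Since the weight $p$ occurs in $A$, the sum above equals $s/2$. Therefore $U=U^1$. $\square$
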